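\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\supp}{supp}
\newcommand{\indic}{\mathbf 1}
\newcommand{\Remarks}{\noindent\textbf{Remarks.} }

\title{Curvature and fractal uncertainty for arbitrary regular sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a fractal uncertainty principle for arbitrary Ahlfors--David regular sets of dimension $\delta\in(0,\frac12]$ and every phase with nonvanishing curvature, with a gain over the volume bound that depends only on $\delta$. Such a gain was known for limit sets of convex co-compact groups with the hyperbolic phase, and for general sets when $\delta>\frac25$.

We also show that for $\delta<\frac13$ and for $\delta>\frac23$ all gain can be lost if the regularity constant grows like a power of $\log(1/h)$. Thus for small $\delta$ the exponent is uniform although the constant cannot be polynomial. The proof compares the entropies of a random polynomial at nearby points, using Hochman's inverse theorem.
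\end{abstract}

\maketitle
\addtocounter{section}{1}

Let $\mathcal U\subset\mathbb R^2$ be open, $\Theta\in C^\infty(\mathcal U;\mathbb R)$, and $\chi\in C_c^\infty(\mathcal U)$. For $0<h<1$ put
$$
\mathcal B(h)f(x)=(2\pi h)^{-1/2}\int_{\mathbb R}e^{i\Theta(x,y)/h}\chi(x,y)f(y)\,dy .
$$
Following Cohen--Dyatlov~\cite{CD1,CD2}, we consider phases which are \emph{curved}:
\begin{equation}\label{e:curved}
\partial_x\partial_y\Theta\neq0,\qquad \partial_x\partial_y\log|\partial_x\partial_y\Theta|\neq0\quad\text{on }\mathcal U .
\end{equation}
Call $X\subset\mathbb R$ \emph{upper $(\delta,C_R)$-regular on scales $h$ to $1$} if for all $h\le r\le r'\le1$, the intersection of $X$ with any interval of length $r'$ is covered by at most $C_R(r'/r)^\delta$ closed intervals of length $r$. Ahlfors--David regular sets have this property~\cite[Lemma~2.8]{BD18}. For two such sets, volume and $L^2$ boundedness give
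$$
\|\indic_X\mathcal B(h)\indic_Y\|_{L^2\to L^2}\le Ch^{\max(0,\frac12-\delta)} .
$$
For $\delta\le\frac12$, Dyatlov--Jin~\cite{DJ18} improved this exponent by an amount depending on $\delta$ and $C_R$. For the flat phase $-xy$ the dependence on $C_R$ is unavoidable~\cite[Proposition~3.17]{DJ17}. Bourgain--Dyatlov~\cite{BD17} removed it for limit sets of convex co-compact groups, by exploiting the group. Cohen--Dyatlov~\cite{CD1} removed it for general regular sets and curved phases when $\frac25<\delta<\frac8{15}$.

We show that curvature suffices however small $\delta$ is.

\begin{theo}\label{t:fup}
For each $\delta\in(0,1)$ there is $\varepsilon_0>0$, depending only on $\delta$, with the following property. If $\Theta$ satisfies~\eqref{e:curved} and $X,Y$ are upper $(\delta,C_R)$-regular on scales $h$ to~$1$, then
\begin{equation}\label{e:fup}
\|\indic_X\mathcal B(h)\indic_Y\|_{L^2(\mathbb R)\to L^2(\mathbb R)}\le Ch^{\frac12-\delta+\varepsilon_0},
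\end{equation}
where $C$ depends only on $\delta,C_R,\Theta,\chi$.
\end{theo}

\Remarks 1. The theorem has content when $\delta<\frac12+\varepsilon_0$. The proof gives $\varepsilon_0=\exp(-\mathcal O(\delta^{-5}))$.

\noindent 2. The phase associated to a hyperbolic surface is curved. Hence the spectral gap of~\cite[Theorem~1]{BD17} follows from the regularity of the limit set alone, see~\S\ref{s:lebesgue}.

\medskip

Call a measure $\mu$ upper $(\delta,C_R)$-regular on scales $h$ to $1$ if its support is, and $\mu(I)\le C_R|I|^\delta$ for all intervals with $h\le|I|\le1$. Theorem~\ref{t:fup} is a special case of the following bound, which extends~\cite[Proposition~4.1]{BD17} from Patterson--Sullivan measures to all regular measures, for curved phases.

\begin{theo}\label{t:measure}
Let $\Theta$ satisfy~\eqref{e:curved} and let $\mu,\nu$ be upper $(\delta,C_R)$-regular on scales $h$ to~$1$. Then, with $\varepsilon_0,C$ as above, the operator
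$$
Tf(x)=\int e^{i\Theta(x,y)/h}\chi(x,y)f(y)\,d\nu(y)
$$
satisfies $\|T\|_{L^2(\nu)\to L^2(\mu)}\le Ch^{\varepsilon_0}$.
\end{theo}

\Remarks 1. In particular, for Ahlfors--David regular $\mu,\nu$ the image of $\chi\cdot(\mu\times\nu)$ under $\Theta$ has power Fourier decay, with exponent depending only on the dimension.

\noindent 2. The proof runs as follows. If decay fails, the functions $y\mapsto\tau\,\partial_x\partial_y\Theta(x,y)$ generate an approximate group. Let $Z$ be a random element of it. For many $y$, the value $Z(y)$ lies in a set with holes at nearly all scales. Proposition~\ref{p:key} then shows that $Z(y)$ almost determines $Z'(y)$, so the pair $(Z(y),Z'(y))$ has dimension less than one. By curvature, this pair is almost invariant under fractal subsets of lines with many different slopes. Proposition~\ref{p:key} now shows that one of its projections has almost full dimension, a contradiction.

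\noindent 3. The fourth moment reduction in \S\ref{s:measure} is of the kind used in~\cite{BD17,CD1}. The construction of an approximate group inside a large spectrum follows Bourgain--Glibichuk--Konyagin~\cite{BGK} and Bourgain~\cite{Bo10}. Proposition~\ref{p:key} rests on Hochman's inverse theorem~\cite{Ho14}. It is closely related to the projection theorems of Orponen~\cite{Or24} and Wu~\cite{Wu25}, which also exploit the comparison of nearby directions.

\medskip

The order of quantifiers in Theorem~\ref{t:fup} is essential.

\begin{theo}\label{t:examples}
Let $\delta\in(0,\frac13)\cup(\frac23,1)$. There exist $\Theta$ satisfying~\eqref{e:curved}, an amplitude $\chi$, constants $c,c'>0$, a sequence $h\to0$, and sets $X,Y$ depending on $h$, such that
$$
\|\indic_X\mathcal B(h)\indic_Y\|_{L^2\to L^2}\ge c\,h^{\max(0,\frac12-\delta)},
$$
and $X,Y$ are upper regular and Ahlfors--David regular of dimension $\delta$ on scales $h$ to~$1$, with constant $(\log(1/h))^{c'}$.
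\end{theo}

\Remarks 1. For $\delta<\frac13$, the constant in~\eqref{e:fup} must therefore be allowed to grow at least like $\exp(C_R^{c})$. No argument which tolerates a loss $h^{-o(1)}$ in the regularity constant can prove Theorem~\ref{t:fup} in this range.

\noindent 2. The sets are built from short digits in a large base, as in the standard examples of discretized sum-product theory, see e.g.~\cite{OdSS}. For $\delta>\frac23$ we use the revivals of the Airy equation~\cite{Ol10} at many scales simultaneously.

\subsection{What is not proved}
We do not obtain an exponent depending only on $\delta$ when $\delta$ is substantially larger than $\frac12$ and $C_R$ is fixed. Theorem~\ref{t:examples} does not exclude one, but shows that for $\delta>\frac23$ its constant would have to be superpolynomial. Our $\varepsilon_0$ is far smaller than the value $\delta/2$ suggested for limit sets by the conjecture of Jakobson--Naud~\cite{JN12}. For $\delta$ near $\frac12$ the explicit exponent of~\cite{CD1} is better than ours.

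\section{Entropy and scales}

\subsection{Local dimensions}

\noindent\textbf{Notation:} Logarithms are to base 2, $e(v)=e^{2\pi iv}$, and $\hat\nu(\xi)=\int e(-\xi s)\,d\nu(s)$. A dyadic interval of level $t\in\mathbb Z$ has length $2^{-t}$, and $[v]_t:=\lfloor2^tv\rfloor$. We write $H$ for Shannon entropy. If a discrete variable $R$ determines $R'$ up to $N$ possibilities, then
$$
H(R'\mid\mathcal C)\le H(R\mid\mathcal C)+\log N,\qquad H(\mathcal C\mid R)\le H(\mathcal C\mid R')+\log N
$$
for every discrete $\mathcal C$. We use this without comment.

Fix $k\in\mathbb N$. For a real random variable $R$ and a discrete variable $\mathcal C$, define the random variable $d_u(R\mid\mathcal C)\in[0,1]$ as follows. On the event $\{[R]_u=a,\ \mathcal C=b\}$ it equals $1/k$ times the entropy of $[R]_{u+k}$ conditioned on this event. We omit $\mathcal C$ when it is trivial. If $R\in[0,1]$ and $m\ge k$, telescoping gives
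\begin{equation}\label{e:telescope}
\frac1m\sum_{u=1}^m\mathbb E\,d_u(R\mid\mathcal C)=\frac1mH([R]_m\mid\mathcal C)+\mathcal O(k/m).
\end{equation}
Concavity of entropy gives
\begin{equation}\label{e:concave}
d_u(R\mid\mathcal C)\ge\mathbb E\big(d_u(R\mid\mathcal C,\mathcal C')\ \big|\ [R]_u,\mathcal C\big).
\end{equation}
We use Hochman's inverse theorem~\cite[Theorem~2.7]{Ho14} in the following form.

\begin{prop}\label{p:hochman}
For all $\beta>0$ and $k\in\mathbb N$ there is $\kappa>0$ such that the following holds for all large $m$. Let $R,R'\in[0,1]$ be independent and assume that
$$
H([R+R']_m)<H([R]_m)+\kappa m.
$$
Then for more than $(1-\beta)m$ values of $u\in\{1,\dots,m\}$,
$$
\mathbb P\big(d_u(R)>1-\beta\big)>1-\beta\quad\text{or}\quad\mathbb P\big(d_u(R')<\beta\big)>1-\beta .
$$
\end{prop}

\subsection{Values of a random polynomial at nearby points}\label{s:key}

Take integers $n\gg m\ge k$ and put
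$$
n':=m(\lfloor n/m\rfloor-1),\qquad \mathcal T:=\{0,m,2m,\dots,n'-m\}.
$$
The symbols $\mathbf P,\mathbf E$ include an additional independent uniform choice of $t\in\mathcal T$ and $u\in\{1,\dots,m\}$.

Let $Z$ be a random real polynomial of degree at most $J$ taking finitely many values, and put $Z_j(w):=Z^{(j)}(w)/j!$. For an integer $l\ge0$ define
$$
\mathcal C_t(w,l):=\big([Z_j(w)]_{t-jl}\big)_{j=0}^J .
$$
This variable records $Z$ on the $2^{-l}$-neighborhood of $w$ with accuracy about $2^{-t}$.

Given $l$ and points $w_0,\dots,w_J$ with $v_i:=2^l(w_i-w_0)\in[-\frac12,\frac12]$, put $\mathcal C_t:=\mathcal C_t(w_0,l)$ and
$$
\zeta_{j,t}:=2^{t-jl}Z_j(w_0)-[Z_j(w_0)]_{t-jl}\in[0,1),
$$
$$
F_t:=\zeta_{0,t},\qquad D^i_t:=\sum_{j=1}^J\big(v_i^j\zeta_{j,t}+\max(0,-v_i^j)\big)\in[0,1].
$$
On each atom of $\mathcal C_t$, the variables $F_t$ and $D_t^i$ differ by constants from $2^tZ(w_0)$ and $2^t(Z(w_i)-Z(w_0))$ respectively.

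The next statement says that for a suitable choice of points, at most scales either the value is uniformly distributed or the difference is deterministic.

\begin{prop}\label{p:key}
Fix $J,k\in\mathbb N$, $\delta,\gamma,\beta\in(0,1)$, and $C_0\ge1$. There is $s_0=s_0(J,\delta)$ such that the following holds for all large $m$ and all $n$ large depending on $m$, uniformly in $Z$.

Assume that $\mathcal W\subset[-C_0,C_0]$ meets at least $2^{\delta\gamma n/2}$ dyadic intervals of level $\lfloor\gamma n\rfloor$. Then there are $l\in[0,\gamma n]$ and $w_0,\dots,w_J\in\mathcal W$ with
\begin{equation}\label{e:separated}
2^{-l-s_0}\le|w_i-w_j|\le2^{-l-1}\quad\text{for }i\ne j,
\end{equation}
such that for $i=1,\dots,J$
\begin{equation}\label{e:key}
\mathbf P\big(d_u(F_t\mid\mathcal C_t)>1-\beta\big)+\mathbf P\big(d_u(D^i_t\mid\mathcal C_t)<\beta\big)\ge1-3\beta .
\end{equation}
\end{prop}

\begin{proof}
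1. Define
$$
\alpha_w(l):=\frac1{\#\mathcal T}\sum_{t\in\mathcal T}H\big([Z(w)]_{t+m}\mid\mathcal C_t(w,l)\big)\in[0,m].
$$
Since $\mathcal C_t(w,l)$ determines $\mathcal C_t(w,l+1)$, this is nondecreasing in $l$. Call $l\ge m$ \emph{bad for $w$} if $\alpha_w(l)-\alpha_w(l-m)>m^{-2}$. These differences sum to at most $m^2$, so at most $m^4$ levels are bad for $w$.

There are $2^{o(n)}$ possibilities for the set of bad levels in $[m,\gamma n]$. Hence this set is the same for all points of some $\mathcal W'\subset\mathcal W$ which meets at least $2^{\delta\gamma n/3}$ dyadic intervals of level $\lfloor\gamma n\rfloor$.

Choose $s_1$ with $2^{\delta s_1/4}\ge2J+2$. Consider the levels $l\in[m,\gamma n-s_1-1]$ which are not bad and satisfy $l+1\in s_1\mathbb Z$. For one of them, some dyadic interval of level $l+1$ has at least $2J+2$ subintervals of level $l+1+s_1$ meeting $\mathcal W'$. Otherwise $\mathcal W'$ would meet only $\mathcal O_m(2^{\delta\gamma n/4})$ intervals of level $\lfloor\gamma n\rfloor$. Taking points in alternate subintervals gives~\eqref{e:separated} with $s_0=s_1+1$, and $l$ is not bad for any $w_i$.

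2. Fix $i\ge1$. The variable $\mathcal C_t(w_0,l-m)$ determines $\mathcal C_t$ and all $[\zeta_{j,t}]_m$ with $j\ge1$. Since $l$ is not bad for $w_0$, the mutual information
$$
I\big([\zeta_{0,t}]_m\,;\,([\zeta_{j,t}]_m)_{j\ge1}\ \big|\ \mathcal C_t\big)
$$
is at most $m^{-2}$ on average over $t$.

On an atom of $\mathcal C_t$, let $\theta$ be the total variation distance between the joint law of these two variables and the product of their laws. By Pinsker's inequality, $\mathbf E\theta\le1/m$. On the same atom let $R,R'$ be independent with the conditional laws of $F_t,D_t^i$, and put
$$
g:=H([R+R']_m)-H([R]_m)\ge-\mathcal O(1).
$$
Up to a constant and an error $\mathcal O_J(1)$, the number $2^m(F_t+D_t^i)$ equals the integer
$$
[\zeta_{0,t}]_m+\Big\lfloor\sum_{j\ge1} v_i^j[\zeta_{j,t}]_m\Big\rfloor,
$$
which takes $\mathcal O(2^m)$ values. Two laws on $N$ points at total variation distance $\theta$ have entropies within $\theta\log N+1$ of each other. Therefore
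$$
\frac1{\#\mathcal T}\sum_{t\in\mathcal T}H\big([Z(w_i)]_{t+m}\mid\mathcal C_t\big)=\alpha_{w_0}(l)+\mathbf Eg+\mathcal O_J(1).
$$
By Taylor's formula, $\mathcal C_t(w_0,l)$ and $\mathcal C_t(w_i,l)$ determine each other up to $\mathcal O_J(1)$ possibilities. Thus
\begin{equation}\label{e:compare}
\alpha_{w_i}(l)=\alpha_{w_0}(l)+\mathbf Eg+\mathcal O_J(1).
\end{equation}

3. The same argument with $w_0$ and $w_i$ exchanged gives $\alpha_{w_0}(l)\ge\alpha_{w_i}(l)-\mathcal O_J(1)$. With~\eqref{e:compare} this yields $\mathbf Eg\le\mathcal O_J(1)$.

Let $\kappa$ come from Proposition~\ref{p:hochman}. For large $m$, Markov's inequality gives $\mathbf P(g\ge\kappa m)\le\beta$. Applying Proposition~\ref{p:hochman} on every atom where $g<\kappa m$, we bound the left-hand side of~\eqref{e:key} below by $(1-\beta)^3$.
\end{proof}

\subsection{Large values of Fourier transforms}

The large spectrum of a regular measure has holes at most scales, and so does a union of a few of its translates.

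\begin{lemm}\label{l:holes}
Fix $\delta,\eta\in(0,1)$ and $C_R$. Let $k$ be large depending on these, let $n$ be large depending on $k$, and put $M=2^n$. Let $\nu$ be a measure on $[-1,1]$, upper $(\delta,C_R)$-regular on scales $1/M$ to $1$, and let $\Xi\subset\mathbb R$ have at most $M^{5\eta}$ elements.

Then for each $t\in\{0,\dots,n-k\}$ there is a set $\mathcal G_t\subset\mathbb R$ such that:
\begin{itemize}
\item inside each dyadic interval of level $t$, the set $\mathcal G_t$ is a union of at most $2^{(1-\delta/2)k}$ dyadic intervals of level $t+k$;
\item if $\max_{b\in\Xi}|\hat\nu(M(\xi-b))|^2\ge M^{-3\eta}$, then $\xi\in\mathcal G_t$ for all but $40\eta n/\delta$ values of $t$.
\end{itemize}
\end{lemm}

\begin{proof}
We may assume that $\nu\ne0$ and $\Xi\neq\emptyset$. Constants in this proof depend only on $C_R$. For $0\le t\le n$ put
$$
G_t(\xi):=2^{\delta(n-t)}\sum_{b\in\Xi}\sum_{K}\big|\widehat{\indic_K\nu}(M(\xi-b))\big|^2,\qquad G_t^*:=G_t*p_t .
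$$
Here $K$ runs over dyadic intervals of length $2^{t-n}$, and $p_t$ is the Poisson kernel of width $2^{-t}$. Note that $p_t*p_{t'}\le2p_t$ for $t'\ge t$, and that $G_t^*$ varies by a bounded factor on intervals of length $2^{-t}$.

Each Fourier transform in the sum, as a function of $\xi$, has spectrum in an interval of length $2^t$. Hence $G_t\le CG_t^*$. The bound on $\nu(K)$ gives $G_t\le CM^{5\eta}$. The covering condition and Cauchy--Schwarz give $G_{t'}\le CG_t$ for $t'\ge t$. Therefore
\begin{equation}\label{e:G1}
G_n\le CG_n^*,\qquad G_{t'}^*\le CG_t^*\quad(t'\ge t),\qquad G_t^*\le CM^{5\eta}.
\end{equation}

The function $(1+v^2)^{-1}$ is comparable to $(\sin\pi v)^2/v^2+(\cos\pi v)^2/(v+\frac12)^2$, whose Fourier transform is supported in $[-1,1]$. So the terms of $G_t$ with the same $b$ are almost orthogonal with respect to a weight comparable to any given translate of $p_t$. It follows that $G_{t+k}*p_t\le C2^{-\delta k}G_t^*$. For any interval $I$ of length $2^{-t}$ and $\xi\in I$ we then have
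\begin{equation}\label{e:G2}
\frac1{|I|}\int_IG_{t+k}^*\le C2^{-\delta k}G_t^*(\xi).
\end{equation}

Let $\mathcal G_t$ be the union of the dyadic intervals of level $t+k$ containing a point where $G_{t+k}^*\ge2^{-\delta k/4}G_t^*$. By~\eqref{e:G2}, each interval of level $t$ contains at most $C2^{(1-3\delta/4)k}$ of them. This gives the first assertion.

If $\xi$ is as in the second assertion, then~\eqref{e:G1} shows that $C^{-1}M^{-3\eta}\le G_t^*(\xi)\le CM^{5\eta}$ for all $t$. Telescoping, we get
$$
\sum_{t=0}^{n-k}\log\frac{G_t^*(\xi)}{G_{t+k}^*(\xi)}\le k(8\eta n+C).
$$
Every term is at least $-C$, and it exceeds $\delta k/4$ when $\xi\notin\mathcal G_t$. So the number of such $t$ is at most $4\delta^{-1}(8\eta n+C+Cn/k)\le40\eta n/\delta$.
\end{proof}

\section{Decay for a curved family of dilations}

The main step towards Theorem~\ref{t:measure} is the following estimate. The measures $\mu_x,\nu_y$ in it may depend on $x,y$ in an arbitrary way.

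\begin{prop}\label{p:main}
For each $\delta\in(0,1)$ there is $\varepsilon=\exp(-\mathcal O(\delta^{-5}))$ such that the following holds. Let $\lambda$ be smooth near a compact rectangle $I_1\times I_2$, with $\lambda\ne0$ and $\partial_x\partial_y\log|\lambda|\ne0$. Put $M=2^n$.

Let $\mathbf m,\mathbf n$ be finitely supported measures on $I_1,I_2$, and let $\mu_x,\nu_y$ be measures on $[-1,1]$ for $x\in\supp\mathbf m$, $y\in\supp\mathbf n$. Assume that all these measures are upper $(\delta,C_R)$-regular on scales $1/M$ to $1$. Then for $n$ large depending on $\delta,C_R,\lambda,I_1,I_2$,
\begin{equation}\label{e:main}
\iiint\big|\hat\nu_y\big(M\lambda(x,y)\tau\big)\big|^2\,d\mu_x(\tau)\,d\mathbf m(x)\,d\mathbf n(y)\le M^{-\varepsilon}.
\end{equation}
\end{prop}

We argue by contradiction, with the parameters
\begin{equation}\label{e:parameters}
\gamma:=\frac\delta{20},\quad J:=\Big\lceil\frac2\gamma\Big\rceil,\quad\eta:=\frac{\delta^3}{10^5J},\quad\beta:=\frac\delta{10^3J}.
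\end{equation}
The number $\varepsilon$ is fixed in Lemma~\ref{l:group} in terms of these. Only afterwards do we choose $k$, then $m$, then $n$, each large depending on $\delta,C_R,\lambda,I_1,I_2$ and on the previous choices. Constants $C$ and $\mathcal O(\cdot)$ do not depend on $k,m,n$.

\subsection{An approximate group of polynomials}

Assume that~\eqref{e:main} fails and put $\rho:=M^{-\gamma}$. The support of $\mathbf n$ is covered by $C\rho^{-\delta}$ intervals of length $\rho$. One of them, say $[y_0,y_0+\rho]$, contributes at least $C^{-1}\rho^\delta M^{-\varepsilon}$ to the integral.

Write $y=y_0+\rho w$ and $\nu_w:=\nu_y$. Let $\mathbf n_1$ be the restriction of $\rho^{-\delta}\mathbf n$ to this interval, in the variable $w\in[0,1]$. It satisfies $\mathbf n_1(I)\le C|I|^\delta$ for $|I|\ge2^{-\gamma n}$.

Let $\mathcal L$ be the group of polynomials in $w$ of degree at most $J$ with coefficients in $M^{-2}\mathbb Z$. Define $P_{x,\tau}\in\mathcal L$ by rounding down the coefficients of the Taylor polynomial of $w\mapsto\tau\lambda(x,y_0+\rho w)$ at $0$. Since $\rho^J\le M^{-2}$, for $w\in[0,1]$ and $y=y_0+\rho w$ we have
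\begin{equation}\label{e:taylor}
P_{x,\tau}(w)=\tau\lambda(x,y)+\mathcal O(M^{-2}),\qquad\rho^{-1}P'_{x,\tau}(w)=\tau\,\partial_y\lambda(x,y)+\mathcal O(M^{-1}).
\end{equation}
Let $\sigma$ be the image of $d\mu_x(\tau)\,d\mathbf m(x)$ under $(x,\tau)\mapsto P_{x,\tau}$, divided by a constant $C\geq1$ so that its mass is at most $1$. Put
$$
\Psi(P):=\int|\hat\nu_w(MP(w))|^2\,d\mathbf n_1(w),\qquad P\in\mathcal L .
$$
Then $0\le\Psi\le C$, and~\eqref{e:taylor} gives $\int\Psi\,d\sigma\ge M^{-2\varepsilon}$.

\begin{lemm}\label{l:group}
For a suitable $\varepsilon=\exp(-\mathcal O(\delta^{-5}))$ there are a finite set $\mathcal A\subset\mathcal L$ and $z\in\mathcal L$ such that
\begin{equation}\label{e:group}
|\mathcal A-\mathcal A|\le M^\eta|\mathcal A|,\qquad\Psi\ge M^{-\eta}\text{ on }\mathcal A,\qquad\sigma(\mathcal A+z)\ge M^{-\eta}.
\end{equation}
Every element of $\mathcal A$ is a signed sum of $\mathcal O(1)$ polynomials $P_{x,\tau}$.
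\end{lemm}

\begin{proof}
We start with two observations. Let $\omega$ be a measure on $\mathcal L$ of mass at most~$1$, supported on $M^{\mathcal O(1)}$ points, with $\int\Psi\,d\omega\ge M^{-\theta}$ for a fixed $\theta\in(0,1)$.

First, by dyadic pigeonholing of the weights of $\omega$, there is a nonempty set $E$ on which $\Psi\ge M^{-2\theta}$ and $\omega\ge M^{-2\theta}/|E|$ pointwise.

Second, $\Psi$ is an integral of characters of $\mathcal L$ against a positive measure of bounded mass. Denoting by $\omega^-$ the reflection of $\omega$, Cauchy--Schwarz gives
$$
\int\Psi\,d(\omega*\omega^-)\ge C^{-1}M^{-2\theta}\ge M^{-3\theta}.
$$

Put $\sigma_0:=\sigma$, $\sigma_{j+1}:=\sigma_j*\sigma_j^-$, and $\theta_j:=4\cdot8^j\varepsilon$. Alternating the two observations, we obtain sets $\mathcal A_j$, with uniform probability measures $\omega_j$, such that
$$
\Psi\ge M^{-\theta_j}\text{ on }\mathcal A_j,\qquad\omega_j\le M^{\theta_j}\sigma_j,\qquad(\omega_j*\omega_j^-)(\mathcal A_{j+1})\ge M^{-\theta_{j+1}}.
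$$
Let $\eta_1$ be a small absolute multiple of $\eta$. Put $j_0:=\lceil(2J+3)/\eta_1\rceil=\mathcal O(\delta^{-5})$ and define $\varepsilon$ by $\theta_{j_0}=\eta_1$.

Since $|\mathcal A_{j_0}|\le CM^{2J+2}$, there is $j<j_0$ with $|\mathcal A_{j+1}|\le M^{\eta_1}|\mathcal A_j|$. By Cauchy--Schwarz, $\mathcal A_j$ has at least $M^{-3\eta_1}|\mathcal A_j|^3$ additive quadruples.

We now use the Balog--Szemer\'edi--Gowers theorem~\cite[\S2.5]{TV}: a finite set $S$ in an abelian group with at least $|S|^3/K$ additive quadruples has a subset $\mathcal A$ with $|\mathcal A|\ge(2K)^{-C_1}|S|$ and $|\mathcal A-\mathcal A|\le(2K)^{C_1}|\mathcal A|$, where $C_1$ is absolute. For $S=\mathcal A_j$ and $\eta_1/\eta$ small, this gives the first two bounds in~\eqref{e:group}, and also $\sigma_j(\mathcal A)\ge M^{-\eta}$. The third bound follows, because $\sigma_j$ is the convolution of $\sigma$ with a measure of mass at most $1$.
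\end{proof}

From now on $Z$ is a uniformly random element of $\mathcal A$. By~\eqref{e:taylor}, both $Z$ and $\rho^{-1}Z'$ are $\mathcal O(1)$ on $[0,1]$.

\subsection{An upper bound for the entropy}

\begin{lemm}\label{l:upper}
There is $w_0\in\supp\mathbf n_1$ such that $U:=Z(w_0)$ and $V:=\rho^{-1}Z'(w_0)$ satisfy
$$
H([U]_n,[V]_n)\le(1-\delta/3)n .
$$
\end{lemm}

\begin{proof}
1. Let $\mathcal W$ be the set of $w\in\supp\mathbf n_1$ with $\mathbb E|\hat\nu_w(MZ(w))|^2\ge M^{-2\eta}$. By~\eqref{e:group} we have $\mathbf n_1(\mathcal W)\ge M^{-2\eta}$. Hence $\mathcal W$ meets at least $C^{-1}M^{-2\eta}2^{\delta\gamma n}\ge2^{\delta\gamma n/2}$ dyadic intervals of level $\lfloor\gamma n\rfloor$. Take $l,w_0,\dots,w_J$ from Proposition~\ref{p:key}, with the notation of~\S\ref{s:key}.

2. Since $w_0\in\mathcal W$, the set
$$
\mathcal A':=\{P\in\mathcal A\colon|\hat\nu_{w_0}(MP(w_0))|^2\ge M^{-3\eta}\}
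$$
has at least $M^{-3\eta}|\mathcal A|$ elements. A translate of $\mathcal A'$ by a uniformly random element of $\mathcal A-\mathcal A$ contains a given point of $\mathcal A$ with probability at least $M^{-4\eta}$. As $|\mathcal A|\le M^{\mathcal O(1)}$, some collection of at most $M^{5\eta}$ translates $a+\mathcal A'$ covers $\mathcal A$.

Apply Lemma~\ref{l:holes} to $\nu_{w_0}$ and the set $\Xi$ of the corresponding numbers $a(w_0)$. Its second assertion applies to every value of $U$, so
$$
\mathbf P(U\notin\mathcal G_{t+u})\le p:=80\eta/\delta .
$$
Let $q$ be the conditional probability of the event $\{U\notin\mathcal G_{t+u}\}$ given $t,u,\mathcal C_t,[U]_{t+u}$. Then $\mathbf Eq\le p$, and the first assertion of Lemma~\ref{l:holes} gives
$$
d_u(F_t\mid\mathcal C_t)\le1-\delta/2+1/k+q .
$$
Since $\beta,1/k\le\delta/8$, it follows that
$$
\mathbf E\,d_u(F_t\mid\mathcal C_t)\le1-\delta/2+1/k+p,\qquad\mathbf P\big(d_u(F_t\mid\mathcal C_t)>1-\beta\big)\le4p/\delta .
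$$
By~\eqref{e:key}, we deduce that $\mathbf E\,d_u(D^i_t\mid\mathcal C_t)\le4p/\delta+4\beta$ for each $i$.

3. By~\eqref{e:separated} and polynomial interpolation, the variables $\mathcal C_t$, $[F_t]_m$, and $[D_t^1]_m,\dots,[D^J_t]_m$ determine $\mathcal C_{t+m}$ up to $\mathcal O(1)$ possibilities. Also $H(\mathcal C_0)=\mathcal O(1)$. Summing over $t\in\mathcal T$ and using~\eqref{e:telescope} and~\eqref{e:parameters}, we get
$$
\frac{H(\mathcal C_{n'})}{n'}\le1-\frac\delta2+\frac1k+p+J\Big(\frac{4p}\delta+4\beta\Big)+\mathcal O\Big(\frac km\Big)\le1-0.48\delta .
$$
The variable $\mathcal C_{n'}$ determines $U$ with accuracy $2^{-n'}$ and $V$ with accuracy $2^{-n'+l+\gamma n}$. Since $l\le\gamma n$ and $n-n'\le2m$,
$$
H([U]_n,[V]_n)\le(1-0.48\delta+2\gamma)n+\mathcal O(m)\le(1-\delta/3)n .\qedhere
$$
\end{proof}

\subsection{End of the proof of Proposition~\ref{p:main}}

The following bound contradicts Lemma~\ref{l:upper}. This is the only place where curvature is used.

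\begin{lemm}\label{l:lower}
With $U,V$ as above, $H([U]_n,[V]_n)\ge(1-\delta/4)n$.
\end{lemm}

\begin{proof}
1. Put $y_*:=y_0+\rho w_0$ and $c(x):=\partial_y\log|\lambda|(x,y_*)$. By assumption, $c$ is bi-Lipschitz on $I_1$. Define
$$
T_x:=\{\tau\in\supp\mu_x\colon P_{x,\tau}\in\mathcal A+z\},\qquad\mathcal X:=\{x\in\supp\mathbf m\colon\mu_x(T_x)\ge M^{-2\eta}\}.
$$
By~\eqref{e:group}, $\mathbf m(\mathcal X)\ge M^{-2\eta}$. So $c(\mathcal X)$ meets at least $2^{\delta\gamma n/2}$ dyadic intervals of level $\lfloor\gamma n\rfloor$.

Apply Proposition~\ref{p:key}, with degree $1$, to the random polynomial $c\mapsto V-cU$ and the set $c(\mathcal X)$. We obtain a new level $l\le\gamma n$ and points $c_0=c(x)$ and $c_1$, where $x\in\mathcal X$. In the rest of the proof $\mathcal C_t,F_t,D_t:=D^1_t$ refer to these choices. Thus
$$
\mathcal C_t=\big([V-c_0U]_t,\ [-U]_{t-l}\big),
$$
and on each atom of $\mathcal C_t$, the variable $D_t$ differs from $2^t(c_0-c_1)U$ by a constant.

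2. Let $\tau$ be independent of $Z$, with law the normalized restriction of $\mu_x$ to $T_x$. Put $a:=Z-P_{x,\tau}$. Then $a\in\mathcal A-\mathcal A-z$, so
$$
I(\tau;a)=H(a)-\log|\mathcal A|\le\eta n .
$$
For $0\le j\le n$, each value of $[\tau]_j$ has probability at most $C2^{-\delta j}M^{2\eta}$. Hence
$$
H([\tau]_j\mid a)\ge\delta j-3\eta n-C .
$$
By~\eqref{e:taylor} and the choice of $c_0$,
\begin{equation}\label{e:line}
\begin{aligned}
U&=a(w_0)+\tau\lambda(x,y_*)+\mathcal O(M^{-1}),\\
V-c_0U&=\rho^{-1}a'(w_0)-c_0a(w_0)+\mathcal O(M^{-1}).
\end{aligned}
\end{equation}
So the variable $\mathcal C':=(a,[V-c_0U]_n)$ is determined by $a$ up to $\mathcal O(1)$ possibilities, and
\begin{equation}\label{e:fiber}
H([-U]_j\mid\mathcal C')\ge\delta j-3\eta n-C,\qquad0\le j\le n .
\end{equation}

3. Put $d':=d_u(D_t\mid\mathcal C_t,\mathcal C')$. Given $a$, by~\eqref{e:line} the variable $U$ lies in the $C/M$-neighborhood of an affine image of $\supp\mu_x$. All the scales of $U$ which enter into $d'$ are at least $1/M$, since $t+u+k\le n$. The covering condition therefore gives
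$$
d'\le\delta+C/k\le\delta+\eta .
$$
On the other hand, \eqref{e:separated} implies that
$$
H([D_t]_m\mid\mathcal C_t,\mathcal C')\ge H\big([-U]_{t-l+m}\mid[-U]_{t-l},\mathcal C'\big)-C .
$$
We sum over $t\in\mathcal T$ and use~\eqref{e:fiber} with $j=n'-l$, together with~\eqref{e:telescope}. This gives $\mathbf Ed'\ge\delta-\delta\gamma-4\eta$. Markov's inequality for $\delta+\eta-d'$ then yields
$$
\mathbf P(d'<\delta/2)\le2\gamma+10\eta/\delta .
$$
By~\eqref{e:concave}, on each atom of $(\mathcal C_t,[D_t]_u)$ where $d_u(D_t\mid\mathcal C_t)<\beta\le\delta/4$, the event $\{d'<\delta/2\}$ has conditional probability at least $\frac12$. Therefore
$$
\mathbf P\big(d_u(D_t\mid\mathcal C_t)<\beta\big)\le4\gamma+20\eta/\delta\le0.21\delta .
$$

4. Now~\eqref{e:key} gives $\mathbf E\,d_u(F_t\mid\mathcal C_t)\ge1-0.21\delta-4\beta\ge1-0.22\delta$. By the chain rule and~\eqref{e:telescope},
$$
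H([V-c_0U]_{n'})\ge\sum_{t\in\mathcal T}H([F_t]_m\mid\mathcal C_t)\ge(1-0.23\delta)n' .
$$
The left-hand side is at most $H([U]_n,[V]_n)+C$, which finishes the proof.
\end{proof}

\section{Fractal uncertainty principle}

\subsection{Proof of Theorem~\ref{t:measure}}\label{s:measure}

We may assume that $h$ is small. By a partition of unity, we may take $\chi$ supported inside a rectangle $I_1\times I_2\subset\mathcal U$ with sides at most $1$. Expanding $\chi$ in an absolutely convergent Fourier series on this rectangle, we reduce to the kernel $e^{i\Theta/h}$, with $\mu,\nu$ restricted to $I_1,I_2$.

Let $M=2^n$ be the largest power of $2$ with $M^5\le1/h$, and put $r:=(2\pi hM)^{1/2}$. Then $r\asymp M^{-2}$ and $r^3/h=\mathcal O(M^{-1})$. Split $I_1,I_2$ into intervals of length $r$, keeping only the $\mathcal O(r^{-\delta})$ intervals which meet the supports.

Let $\mathbf m,\mathbf n$ give mass $r^\delta$ to each of their left endpoints. For such endpoints $x,y$, let $\mu_x,\nu_y$ be the restrictions of $r^{-\delta}\mu,r^{-\delta}\nu$ to the corresponding intervals, rescaled to $[0,1]$. All these measures are upper $(\delta,\mathcal O(C_R))$-regular on scales $1/M$ to $1$.

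Bounding the norm of $TT^*$ by its Hilbert--Schmidt norm, we have
$$
\|T\|^4\le\iint\Big|\int e^{i(\Theta(x,y)-\Theta(x',y))/h}\,d\nu(y)\Big|^2d\mu(x)\,d\mu(x').
$$
Split the inner integral into the intervals of length $r$ and apply Cauchy--Schwarz. Expand the square, exchange the roles of the two variables, and do the same for $\mu$. In each resulting term, $x,x'$ lie in one interval and $y,y'$ lie in one interval. With $\lambda:=\partial_x\partial_y\Theta$ evaluated at the left endpoints, we have there
$$
\Theta(x,y)-\Theta(x',y)-\Theta(x,y')+\Theta(x',y')=\lambda\cdot(x-x')(y-y')+\mathcal O(r^3).
$$
Rescaling, we arrive at
$$
\|T\|^4\le C\iiiint\big|\hat\nu_y\big(M\lambda(x,y)(\tau-\tau')\big)\big|^2\,d\mu_x(\tau)\,d\mu_x(\tau')\,d\mathbf m(x)\,d\mathbf n(y)+\frac CM .
$$
For each $x$, fix the value of $\tau'\in[0,1]$ which maximizes the integral in $\tau,y$, and translate $\mu_x$ by $-\tau'$. By~\eqref{e:curved}, Proposition~\ref{p:main} applies and gives $\|T\|^4\le CM^{-\varepsilon}$. This proves Theorem~\ref{t:measure} with $\varepsilon_0=\varepsilon/20$.\qed

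\subsection{Proof of Theorem~\ref{t:fup}}\label{s:lebesgue}

The measures $\mu=h^{\delta-1}\indic_X\,dx$ and $\nu=h^{\delta-1}\indic_Y\,dy$ are upper $(\delta,C_R)$-regular on scales $h$ to $1$. For these measures
$$
\|\indic_X\mathcal B(h)\indic_Y\|=(2\pi h)^{-1/2}h^{1-\delta}\|T\|,
$$
so Theorem~\ref{t:measure} gives~\eqref{e:fup}.\qed

\medskip

For a convex co-compact hyperbolic surface with limit set $\Lambda\subset\mathbb R$ of dimension~$\delta$, the relevant phase is
$$
\Theta(x,y)=2\log_e|x-y|-\log_e(1+x^2)-\log_e(1+y^2),
$$
see~\cite[\S4.3]{BD17}. Here $\partial_x\partial_y\Theta=2(x-y)^{-2}$, so~\eqref{e:curved} holds. For $\rho\in(0,1)$, the $h^\rho$-neighborhood of $\Lambda$ is covered by $\mathcal O(h^{\rho-1})$ translates of its $h$-neighborhood, and these are upper regular. Letting $\rho\to1$, Theorem~\ref{t:fup} and~\cite[Theorem~3]{DZ16} recover the fact that the Selberg zeta function has finitely many zeroes in $\{\operatorname{Re}s>\delta-\varepsilon'\}$ for every $\varepsilon'<\varepsilon_0(\delta)$.

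\section{Sets with slowly growing regularity constant}

In this section we prove Theorem~\ref{t:examples}. Fix a large integer $K$ depending on $\delta$. Let $n\to\infty$ and put $q:=n^K$, $W:=\lfloor q^\delta/2\rfloor$, and
$$
\Omega:=\Big\{\sum_{j=1}^nd_jq^{-j}\colon d_j\in\mathbb Z,\ |d_j|\le W\Big\},\qquad Y:=\Omega+\tfrac12[-q^{-n},q^{-n}],\qquad X:=1+Y .
$$
In both cases below $h\asymp q^{-n}$.

If $K\delta\ge1$, then $(2W+1)^j\asymp q^{\delta j}$ uniformly for $0\le j\le n$. The set $Y$ consists of $(2W+1)^j$ congruent pieces, lying in intervals of length $q^{-j}$ centered at distinct points of $q^{-j}\mathbb Z$. Hence $X,Y$ are upper regular, and Ahlfors--David regular with respect to normalized Lebesgue measure, with constant $\mathcal O(q^2)\le(\log(1/h))^{2K+1}$. Note also that $Y$ shrinks to $\{0\}$ as $n\to\infty$.

\subsection{The case $\delta<\frac13$}

Take $\Theta=(x+y)^3$ on $\{x+y>0\}$. It is curved, since $\partial_x\partial_y\Theta=6(x+y)$. Let $\chi=1$ near $(1,0)$, and put $h:=(2\pi q^n)^{-1}$.

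For $x\in1+\Omega$ and $y\in\Omega$ we have $x+y=\sum_{j=0}^nb_jq^{-j}$ with integers $|b_j|\le2W$. In the expansion
$$
\frac{\Theta(x,y)}{2\pi h}=\sum_{i,j,l}b_ib_jb_l\,q^{n-i-j-l},
$$
every term is either an integer or at most $(2W)^3/q$ in absolute value. So the sum is within $(n+1)^3q^{3\delta-1}$ of an integer, and this tends to $0$ if $K(1-3\delta)>3$.

It follows that $\operatorname{Re}e^{i\Theta/h}\ge\frac12$ on $X'\times Y'$, where $X'\subset X$ and $Y'\subset Y$ are the $q^{-n}/1000$-neighborhoods of $1+\Omega$ and $\Omega$. Testing on the indicator functions of these sets gives
$$
\|\indic_X\mathcal B(h)\indic_Y\|\ge ch^{-1/2}|X'|^{1/2}|Y'|^{1/2}\ge ch^{\frac12-\delta}.
$$

\subsection{The case $\delta>\frac23$}

Take $\Theta=\frac23(x-y)^{3/2}$ on $\{x>y\}$. It is curved, since $\partial_x\partial_y\Theta=-\frac12(x-y)^{-1/2}$. Let $\chi(x,y)=\chi_0(x-y)\chi_1(y)$, where $\chi_0\in C_c^\infty((\frac34,\frac54))$, $\chi_0(1)=1$, and $\chi_1\in C_c^\infty(\mathbb R)$ equals $1$ on $[-\frac12,\frac12]$. Put $\xi_0:=q^n/3$ and $h:=(2\pi\xi_0)^{-1}$.

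Let $\mathcal B_0$ be the convolution operator obtained by omitting $\chi_1$. By stationary phase, it multiplies $e(\xi y)$ by
$$
b(\xi)=e^{i\pi/4}\sqrt{2p}\,\chi_0(p^2)\,e^{-ip^3/(3h)}+\mathcal O(h),\qquad p:=\xi/\xi_0,
$$
uniformly for $p$ near $1$. It is also bounded on $L^2(\mathbb R)$ uniformly in $h$.

Put $w:=W/(2q)$ and $A:=\lceil n/w\rceil$. If $K(3\delta-2)>6$, then $n^3A^3/q\to0$. Define the $1$-periodic function
$$
g(y):=\prod_{j=0}^{n-1}\sum_{a=1}^{A-1}\sin(\pi a/A)\,e(aq^jy).
$$
Its frequencies $\omega=\sum_ja_jq^j$ are distinct and satisfy $\omega/\xi_0\to0$. For $\xi=\xi_0+\omega$ we have
$$
\frac{p^3}{6\pi h}=\frac{\xi_0}3+\omega+\frac{3\omega^2}{q^n}+\frac{3\omega^3}{q^{2n}}.
$$
Expanding as in the previous case, the sum of the last three terms is within $\mathcal O(n^3A^3/q)$ of an integer. Thus $b(\xi_0+\omega)=b_0+o(1)$ uniformly in $\omega$, where $|b_0|=\sqrt2$. Put $f(y):=e(\xi_0y)g(y)$. By Parseval's identity,
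\begin{equation}\label{e:revival}
\|\mathcal B_0f-b_0f\|=o(1)\|f\|
\end{equation}
in $L^2$ of any interval of length $1$.

It remains to see that $g$ concentrates on $Y$ modulo $1$. Again by Parseval's identity, in $L^2$ of a period,
$$
\|(1-e(q^jy))g\|^2\le\pi^2A^{-2}\|g\|^2,\qquad0\le j<n .
$$
Moreover $|1-e(v)|\ge4\operatorname{dist}(v,\mathbb Z)$. So all but a fraction $n/(Aw)^2\le1/n$ of the mass of $|g|^2$ on $[-\frac12,\frac12]$ lies in the set where $\operatorname{dist}(q^jy,\mathbb Z)\le w$ for all $0\le j<n$.

This set is contained in $Y$. Indeed, let $N_j$ be an integer nearest to $q^jy$. Then $N_0=0$, and the digits $d_j:=N_j-qN_{j-1}$ satisfy $|d_j|\le qw+\frac12\le W$ for $1\le j\le n$.

Finally, put $f_0:=\indic_{[-1/2,1/2]}f$. For large $n$, the support of $\chi_0$ gives $\indic_X\mathcal B(h)f_0=\indic_X\mathcal B_0f$. By~\eqref{e:revival} and the concentration of $g$,
$$
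\|\indic_X\mathcal B(h)\indic_Yf_0\|\ge\|\indic_X\mathcal B_0f\|-C\|f_0-\indic_Yf_0\|\ge(\sqrt2-o(1))\|f_0\| .
$$
This finishes the proof of Theorem~\ref{t:examples}.\qed

\begin{thebibliography}{BGK06}

\bibitem[Bo10]{Bo10} J. Bourgain, \emph{The discretized sum-product and projection theorems}, J. Anal. Math. \textbf{112} (2010), 193--236.

\bibitem[BD17]{BD17} J. Bourgain and S. Dyatlov, \emph{Fourier dimension and spectral gaps for hyperbolic surfaces}, Geom. Funct. Anal. \textbf{27} (2017), 744--771.

\bibitem[BD18]{BD18} J. Bourgain and S. Dyatlov, \emph{Spectral gaps without the pressure condition}, Ann. of Math. \textbf{187} (2018), 825--867.

\bibitem[BGK06]{BGK} J. Bourgain, A. Glibichuk, and S. Konyagin, \emph{Estimates for the number of sums and products and for exponential sums in fields of prime order}, J. London Math. Soc. \textbf{73} (2006), 380--398.

\bibitem[CD26a]{CD1} A. Cohen and S. Dyatlov, \emph{A $\frac1{40}$ spectral gap for surfaces with $\delta=\frac12$}, arXiv:2609.30261.

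\bibitem[CD26b]{CD2} A. Cohen and S. Dyatlov, \emph{Nonlinear uncertainty principle}, arXiv:2610.37549.

\bibitem[DJ17]{DJ17} S. Dyatlov and L. Jin, \emph{Resonances for open quantum maps and a fractal uncertainty principle}, Comm. Math. Phys. \textbf{354} (2017), 269--316.

\bibitem[DJ18]{DJ18} S. Dyatlov and L. Jin, \emph{Dolgopyat's method and the fractal uncertainty principle}, Anal. PDE \textbf{11} (2018), 1457--1485.

\bibitem[DZ16]{DZ16} S. Dyatlov and J. Zahl, \emph{Spectral gaps, additive energy, and a fractal uncertainty principle}, Geom. Funct. Anal. \textbf{26} (2016), 1011--1094.

\bibitem[Ho14]{Ho14} M. Hochman, \emph{On self-similar sets with overlaps and inverse theorems for entropy}, Ann. of Math. \textbf{180} (2014), 773--822.

\bibitem[JN12]{JN12} D. Jakobson and F. Naud, \emph{On the critical line of convex co-compact hyperbolic surfaces}, Geom. Funct. Anal. \textbf{22} (2012), 352--368.

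\bibitem[Ol10]{Ol10} P. Olver, \emph{Dispersive quantization}, Amer. Math. Monthly \textbf{117} (2010), 599--610.

\bibitem[Or24]{Or24} T. Orponen, \emph{On the projections of Ahlfors regular sets in the plane}, arXiv:2410.06872.

\bibitem[OSS23]{OdSS} T. Orponen, N. de Saxc\'e, and P. Shmerkin, \emph{On the Fourier decay of multiplicative convolutions}, arXiv:2309.03068.

\bibitem[TV06]{TV} T. Tao and V. Vu, \emph{Additive combinatorics}, Cambridge University Press, 2006.

\bibitem[Wu25]{Wu25} M. Wu, \emph{Projection theorems with countably many exceptions and applications to the exact overlaps conjecture}, arXiv:2503.21923.

\end{thebibliography}

\end{document}
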